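\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ih}{I_{\mathrm{hit}}}
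\DeclareMathOperator{\Per}{Per}

\title{Sharp metastability transition for the dilute Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Glauber dynamics for the bond-diluted Ising model on $\Z^d$, $d\ge2$, started from the minus configuration in a small positive field $h$. Bodineau, Graham and Wouts showed that rare diluted regions catalyse the appearance of the plus phase, and deduced an upper bound on the relaxation time. We prove that this time is $\exp((\lambda_c+o(1))/h^{d-1})$, where $\lambda_c$ solves a variational problem over catalysts and growing sequences of droplets. The result holds at all but countably many temperatures below the slab percolation threshold.
\end{abstract}

\section{Introduction}

A negatively magnetised ferromagnet placed in a weak positive field $h$ keeps its magnetisation until a large droplet of the plus phase appears and spreads. For the kinetic Ising model at fixed temperature, Aizenman and Lebowitz \cite{AL} predicted that this takes a time exponential in $1/h^{d-1}$. Schonmann \cite{S} proved this at low temperature, with different constants in the two bounds. Schonmann and Shlosman \cite{SS} then found the constant in the plane: it is one third of the free energy of a critical Wulff droplet. See \cite{GMV} for a finer description in finite volume and \cite{CM} for the regime of vanishing temperature.

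Real materials tend to nucleate on impurities. Bodineau, Graham and Wouts \cite{BGW} studied this effect by deleting a random fraction of the edges of $\Z^d$. They showed that a rare region with fully diluted walls acts as a catalyst. This gives an upper bound on the relaxation time which can be far below its undiluted counterpart, however weak the dilution. Their bound uses one particular family of catalysts. It leaves open what the relaxation time is, and whether it has a well-defined exponential rate at all. To our knowledge, these questions have not been answered in any dimension. Our purpose is to answer them.

\subsection{The dilute Ising model}

Fix $d\ge2$ and $p\in(p_c,1)$, where $p_c$ is the bond percolation threshold of $\Z^d$. The \emph{environment} $J$ consists of independent Bernoulli$(p)$ variables on the edges, with law $\P$ and expectation $\E$. For a finite $\Lambda\subset\Z^d$ and $\xi\in\{\pm1\}^{\Z^d}$, let $\mu^\xi_{\Lambda,h}$ be the probability measure on configurations equal to $\xi$ outside $\Lambda$ with weights
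\[\exp\Big(\beta\sum_{xy\cap\Lambda\ne\varnothing}J_{xy}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big).\]
We write $\mu^\pm$ for the limits of $\mu^\pm_{\Lambda,0}$ as $\Lambda\uparrow\Z^d$, which depend on $J$, and set $m^*=\E\mu^+(\sigma_0)$.

In the \emph{Glauber dynamics} $(\sigma_t)_{t\ge0}$, each spin is resampled at rate one from its conditional law in the field $h$. It starts with all spins equal to $-1$. Probability and expectation for a fixed environment are denoted by $\mathbf P$ and $\mathbf E$.

Let $\hat\beta_c=\hat\beta_c(d,p)$ be the slab percolation threshold of the averaged random-cluster measure, as defined by Wouts \cite{W1,W2}. It is finite because $p>p_c$.

\subsection{Main result}

\begin{theorem}\label{th:main}
For all but countably many $\beta>\hat\beta_c$, there exists $\lambda_c\in(0,\infty)$ with the following property. Let $\lambda>0$ and $t=\exp(\lambda/h^{d-1})$. Then for every local function $f$, in $\P$-probability as $h\downarrow0$,
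\[\mathbf Ef(\sigma_t)\to\begin{cases}\mu^-(f)&\text{if }\lambda<\lambda_c,\\ \mu^+(f)&\text{if }\lambda>\lambda_c.\end{cases}\]
\end{theorem}

The constant is given in Definition~\ref{def:lambda}. A catalyst is a surface along which the surface tension is abnormally low. One adds the cost of finding it in the environment to the cost of growing a droplet on it within time $t$. The threshold is reached when the least total cost equals the entropy $d\lambda$ of the positions within distance $t$ of the origin.

Our approach comes from the work of Duminil-Copin and Hartarsky \cite{DH} on bootstrap percolation, which builds on that of Holroyd \cite{H}. They prove a sharp transition without identifying the best way to grow. Local costs are obtained by sub-additivity and assembled into a work functional on pairs of nested droplets. The threshold is the least total work of an increasing sequence of droplets. Any growth history can be rearranged into such a sequence, because adding the same droplet to both arguments can only reduce the work.

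We follow this plan, with unions in place of their Minkowski sums. Two obstacles are new. First, spins can flip back, and droplets can be trapped by the catalyst that produced them. We use the censoring inequality of Peres and Winkler \cite{PW} and replace the dynamics by a pure growth process with the same marginals. Second, the work is not monotone in the environment. We therefore need to control the large deviations of the whole surface energy functional, rather than of its value at one droplet.

The equilibrium input is Theorem~\ref{th:wouts}, due to Wouts. Surfaces of reduced tension, paid for by a large deviation cost, already appear in his work \cite{W3} on slow relaxation at zero field. They also appear in that of Dembin and Th\'eret \cite{DT} on maximal flows. Our covering arguments follow the $L^1$ theory of phase coexistence \cite{B,CP,BIV}.

\subsection{Organization of the paper}

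Section~\ref{sec:setup} introduces the surface tension, droplets and the constant $\lambda_c$. Section~\ref{sec:env} describes the macroscopic limits of rare environments. The upper and lower bounds on the relaxation time are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Section~\ref{sec:future} lists some remaining questions.

\section{Setup}\label{sec:setup}

Throughout, $N=h^{1-d}$ and $A_h=\{x\in\Z^d:hx\in A\}$ for $A\subseteq\R^d$. A \emph{region} is a finite union of closed cubes of arbitrary orientations. We write $A\Subset V$ if the closure of $A$ lies in the interior of $V$. Constants $C$ may change from line to line, and depend only on $d,p,\beta$ unless we say otherwise.

\subsection{Probabilistic tools}

For a finite subgraph $\Lambda$ of $\Z^d$ and a field $g\in\R^\Lambda$, let $Z_\Lambda(g)$ and $\langle\cdot\rangle_g$ be the partition function and expectation with free boundary condition. We write $Z^\xi_\Lambda(g)$ when there is a boundary condition $\xi$. Set
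\[\Phi_\Lambda(g)=\log\frac{Z_\Lambda(|g|)}{Z_\Lambda(g)},\qquad T(\Lambda,\zeta)=\log\frac{Z^+_\Lambda(0)}{Z^\zeta_\Lambda(0)}.\]
The second quantity is an instance of the first, with infinite fields on the outer boundary. Ginibre's inequality $|\langle\sigma_A\rangle_g|\le\langle\sigma_A\rangle_{|g|}$ \cite{G} shows that $\Phi\ge0$ is non-decreasing in each coupling, and in each $|g_x|$ when the signs are fixed. Opening an edge changes $\Phi$ by at most $2\beta$, and $|\Phi(g)-\Phi(g')|\le2\|g-g'\|_1$.

Call an edge $xy$ \emph{broken} in $\zeta$ if $\zeta_x\ne\zeta_y$. Let $\Lambda_1,\dots,\Lambda_m$ be finite sets, no two of which meet a common edge. Suppose that $g$ vanishes on them and $g_x\zeta_x\ge0$ elsewhere. Adding the edges that meet the $\Lambda_i$ and sending the other fields to infinity gives
\begin{equation}\label{eq:glue}
\Phi_\Lambda(g)\le\sum_iT(\Lambda_i,\zeta)+2\beta\,\#\{\text{broken edges of $\Lambda$ meeting no }\Lambda_i\}.
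\end{equation}

The next bound plays the role of the minimal sections of \cite{B}. A similar estimate is used in \cite{AP}.

\begin{lemma}[Sections]\label{lem:section}
Let $\Lambda=\Lambda_1\sqcup\Gamma\sqcup\Lambda_2$, with no edge between $\Lambda_1$ and $\Lambda_2$. Let $g\le g'$ agree on $\Lambda_1$, and let $\phi\ge0$ be supported on $\Lambda_1$. Then
\[\log\frac{Z(g'+\phi)}{Z(g')}-\log\frac{Z(g+\phi)}{Z(g)}\le C\sum_{x\in\Gamma}\big(\langle\sigma_x\rangle_{g'+\phi}-\langle\sigma_x\rangle_g\big).\]
\end{lemma}
\begin{proof}
The function $\Psi=\log\langle e^{\phi\cdot\sigma}\mid\sigma_\Gamma\rangle$ is the same for $g$ and $g'$. By Jensen's inequality, the left-hand side is
\[-\log\langle e^{-\Psi}\rangle_{g'+\phi}-\log\langle e^{\Psi}\rangle_g\le\langle\Psi\rangle_{g'+\phi}-\langle\Psi\rangle_g.\]
One spin flip changes $\Psi$ by at most $8d\beta$, so it remains to couple the two measures monotonically.
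\end{proof}

Let $P^S_t$ be the semigroup of the dynamics in which only the spins in $S$ are updated. A law $\rho$ is \emph{Gibbs} in $\Lambda$ if its conditional law given $\sigma=\xi$ outside $\Lambda$ is $\mu^\xi_{\Lambda,h}$. It is \emph{sub-Gibbs} in $\Lambda$ if this conditional law has a non-increasing density with respect to $\mu^\xi_{\Lambda,h}$. This property passes to mixtures and to subsets of $\Lambda$, and holds for the minus configuration. We denote stochastic domination by $\preceq$.

\begin{lemma}[Censoring \cite{PW}]\label{lem:censor}
Let $\rho$ be sub-Gibbs in $\Lambda$, let $S\subseteq S'\subseteq\Lambda$ and $t\in[0,\infty]$. Then $\rho P_t^S$ is sub-Gibbs in $\Lambda$ and $\rho\preceq\rho P^S_t\preceq\rho P_t^{S'}$.
\end{lemma}
\begin{proof}
Condition on the spins outside $\Lambda$, and let $f$ be the density with respect to $\mu=\mu^\xi_{\Lambda,h}$. By reversibility, $\rho P_t^S$ has density $P_t^Sf$, which is non-increasing. If $f'$ is non-increasing and $g$ is non-decreasing, each single-site generator satisfies $\mu(g\mathcal L_xf')\ge0$. Hence $t'\mapsto\mu(P^S_{t'}f\cdot P^{S'}_{t-t'}g)$ is non-increasing. This proves the second domination, and the first is the case of an empty set.
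\end{proof}

\begin{lemma}[Small sets relax quickly]\label{lem:fast}
For every $\e>0$ there is $\gamma_\e>0$ such that the following holds for small $h$. If $|S|\le4\gamma_\e h^{-d}$ and $t\ge e^{\e N}$, then $\|\rho P^S_t-\rho P^S_\infty\|_{\mathrm{TV}}\le e^{-N^2}$ for all $\rho$ and $J$.
\end{lemma}
\begin{proof}
Partition $\Z^d$ into cubes of side $\ell=\lceil|S|^{1/d}\rceil$. For some shift of the partition, at most $d|S|/\ell$ edges of $S$ join different cubes. Order $S$ cube by cube, and lexicographically in each cube. Every initial segment is then joined to the rest of $S$ by at most $C|S|^{1-1/d}$ edges. The canonical path bound \cite{S,BKMP}, which is uniform in boundary conditions and bounded fields, gives a spectral gap of at least $\exp(-C|S|^{1-1/d})$. Every configuration has probability at least $e^{-C|S|}$, so the claim follows.
\end{proof}

\subsection{The surface tension and its cost}

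A \emph{box} $b$ is a closed cube with centre $x_b$, side $r_b$ and a distinguished unit normal $\nu_b$ to one of its faces. Let $\mathbb H_b=\{y:(y-x_b)\cdot\nu_b\le0\}$, and let $\zeta^b$ be $+1$ on $\mathbb H_b$ and $-1$ elsewhere. Set $T(b)=T(b\cap\Z^d,\zeta^b)$, so that $0\le T(b)\le C(r_b+1)^{d-1}$.

The first two parts of the next proposition are due to Wouts \cite{W2}, who also obtained the third for almost every $\beta$. We give proofs in the form that we need.

\begin{proposition}\label{prop:tension}
There are a continuous function $\tau(\nu)$ and a lower semicontinuous function $\cI(\nu,\theta)\in[0,\infty]$, both even in $\nu$, with the following properties. Limits are over boxes with normal $\nu$ and side $r\to\infty$, and $\e>0$ is arbitrary.
\begin{enumerate}
\item \textup{(Upper deviations)} $r^{1-d}\E T(b)\to\tau(\nu)$ and $r^{1-d}\log\P(T(b)>(\tau(\nu)+\e)r^{d-1})\to-\infty$.
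\item \textup{(Lower deviations)} $\cI(\nu,\cdot)$ is convex and non-increasing, and
\begin{align*}
\limsup r^{1-d}\log\P\big(T(b)\le\theta r^{d-1}\big)&\le-\cI(\nu,\theta),\\
\liminf r^{1-d}\log\P\big(T(b)\le(\theta+\e)r^{d-1}\big)&\ge-\cI(\nu,\theta).
\end{align*}
\item \textup{(Positivity)} For all but countably many $\beta$, we have $\cI(\nu,\theta)>0$ if and only if $\theta<\tau(\nu)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $b_0$ be a box with side $r_0$ and normal $\nu_0$, and let $\delta=|\nu-\nu_0|+1/r_0$ be small. Take the plane at distance $z\le\sqrt r$ from the middle plane of $b$. Tile it by $(d-1)$-cubes of side $(1+C\delta)r_0$, aligned with $b_0$ up to an angle $O(\delta)$. Place an integer translate of $b_0$ within bounded distance of each centre, and keep the translates $b_1,\dots,b_m$ lying well inside $b$. Define $\zeta$ to be $\zeta^{b_i}$ on and next to $b_i$, to be $\zeta^b$ outside $b$, and to change sign across the tiled plane elsewhere. By \eqref{eq:glue},
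\begin{equation}\label{eq:tile}
T(b)\le\sum_{i=1}^mT(b_i)+C\Big(\delta+\frac{z+r_0}r\Big)r^{d-1},\qquad m\le(r/r_0)^{d-1},
\end{equation}
and the $T(b_i)$ are independent copies of $T(b_0)$.

(1) Taking expectations shows that $\tau$ exists and is Lipschitz in $\nu$, locally uniformly in $\beta$. Fix $r_0$ large and $\nu_0=\nu$. By Hoeffding's inequality, the right-hand side of \eqref{eq:tile} exceeds $(\tau(\nu)+\e)r^{d-1}$ with probability at most $e^{-cr^{d-1}}$, where $c=c(\e,r_0)>0$. Varying $z$ gives a number of independent trials that tends to infinity.

(2) Let $\cI_+$ and $\cI_-$ be the upper and lower limits of $-r^{1-d}\log\P(T(b)\le\theta r^{d-1})$. Requiring $T(b_i)\le\theta_0r_0^{d-1}$ for all $i$ gives $\cI_+(\nu,\theta)\le\cI_-(\nu_0,\theta_0)$ whenever $\theta>\theta_0+C|\nu-\nu_0|$. Thus $\cI(\nu,\theta)=\lim_{\e\downarrow0}\cI_\pm(\nu,\theta+\e)$ does not depend on the sign and is lower semicontinuous. Imposing two different thresholds on prescribed proportions of the $b_i$ proves convexity.

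(3) By (1), $\cI$ vanishes for $\theta\ge\tau(\nu)$. For the converse, write $\tau=\tau_{p,\beta}$. It is non-decreasing in $\beta$ and Lipschitz in $\nu$. Hence, for $\beta$ outside a countable set, it is continuous in $\beta$ for all $\nu$. Fix such a $\beta$.

As a function of one coupling $a\in[0,\beta]$, the quantity $T(b)$ is a constant plus $\log\frac{1+c\tanh a}{1+c'\tanh a}$, where $c,c'\in[-1,1]$. Its derivatives at different points of $[0,\beta]$ are therefore comparable. Summing over edges gives $\partial_p\E T\le C\partial_\beta\E T$ near $(p,\beta)$. It follows that $\tau_{p-\delta,\beta}\ge\tau_{p,\beta-C\delta}$, so $\tau_{p-\delta,\beta}\to\tau_{p,\beta}$ as $\delta\downarrow0$.

We now use Marton's coupling \cite{Ma}. Sample $J$ conditionally on $\cA=\{T(b)\le\theta r^{d-1}\}$, one edge at a time, and let $q_e$ be the conditional probability that $J_e=1$. With the same uniform variables, sample an environment $J'$ of parameter $p-\delta$. By Pinsker's inequality and the chain rule for entropy, the expected number of edges with $J'_e>J_e$ is
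\[\sum_e\E(p-\delta-q_e)_+\le\sum_e\frac{\E(p-q_e)^2}{4\delta}\le\frac{-\log\P(\cA)}{8\delta}.\]
Hence $\tau_{p-\delta,\beta}(\nu)\le\theta+\beta\,\cI(\nu,\theta)/(4\delta)$. If $\cI(\nu,\theta)=0$, letting $\delta\downarrow0$ gives $\theta\ge\tau(\nu)$.
\end{proof}

\subsection{Profiles}

The \emph{profile} of a configuration is the function
\[u_h(y)=\frac{\sigma_{\lfloor y/h\rfloor}+m^*}{2m^*},\qquad y\in\R^d.\]
Its local averages are close to $1$ in the plus phase and to $0$ in the minus phase. It belongs to the space $\cX$ of functions bounded by $1/m^*$, which is compact and metrisable in the weak-$*$ topology.

\begin{theorem}[Wouts \cite{W1,W2}]\label{th:wouts}
For all but countably many $\beta>\hat\beta_c$, we have $m^*>0$, the function $\tau$ extends to a norm, and the following holds. For every cube $Q=[-n,n]^d$ and every $M$, there is $P$ such that
\[\limsup_{h\to0}N^{-1}\log\E\mu^-_{Q_h,0}(u_h\notin\cO)\le-M\]
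for every open $\cO\subseteq\cX$ containing all functions that agree on $Q$ with the indicator of a set of perimeter at most $P$.
\end{theorem}

The last assertion is the exponential tightness estimate of \cite{W2}. It is stated there for block averages in $L^1$, which implies this weak form. From now on, $\beta$ is such that Theorem~\ref{th:wouts} and Proposition~\ref{prop:tension}(3) hold.

\subsection{Droplets and catalysts}

A \emph{droplet} is a bounded set $E\subset\R^d$ of finite perimeter, considered up to null sets. Its reduced boundary and outer normal are $\partial^*E$ and $\nu_E$. We write $\cH$ for the $(d-1)$-dimensional Hausdorff measure, and \emph{rectifiable} means countably $\cH$-rectifiable. Standard facts about these notions can be found in \cite{Mag}. In particular, the normals of two rectifiable sets agree up to sign almost everywhere on their intersection.

\begin{definition}[Catalyst]
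A \emph{catalyst} is a Borel function $s$ which vanishes outside a rectifiable set $\Sigma$, satisfies $0\le s\le\tau(\nu_\Sigma)$ on $\Sigma$, and has finite \emph{cost}
\[\cK(s)=\int_\Sigma\cI\big(\nu_\Sigma,\tau(\nu_\Sigma)-s\big)\,d\cH.\]
The surface energy and the energy of a droplet are
\[\cF_s(E)=\int_{\partial^*E}(\tau(\nu_E)-s)\,d\cH,\qquad\cE_s(E)=\cF_s(E)-2m^*|E|.\]
\end{definition}

By lower semicontinuity, $\min_\nu\cI(\nu,(1-\delta)\tau(\nu))>0$ for every $\delta>0$. Hence
\begin{equation}\label{eq:coercive}
\int_{\partial^*E}s\,d\cH\le\delta\cF_0(E)+C_\delta\,\cK(s\1_{\partial^*E}).
\end{equation}
The inequality $\1_{\partial^*(E\cup F)}+\1_{\partial^*(E\cap F)}\le\1_{\partial^*E}+\1_{\partial^*F}$ holds $\cH$-almost everywhere. The energy is therefore \emph{submodular}:
\[\cE_s(E\cup F)+\cE_s(E\cap F)\le\cE_s(E)+\cE_s(F).\]

Let $B=\{x:x\cdot\nu\le d\tau(\nu)/m^*\text{ for all }\nu\}$. The Wulff inequality reads $\cF_0(E)\ge m^*|B|^{1/d}|E|^{1-1/d}$, with equality for dilates of $B$. Thus $\cE_0(E)\ge-m^*|E|$ for $E\subseteq B$, with equality for $E=B$. By submodularity, every droplet $E$ satisfies
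\begin{equation}\label{eq:B}
\cE_0(E\cup B)\le\cE_0(E)-m^*|B\setminus E|.
\end{equation}
In this sense $B$ is supercritical.

\subsection{The sharp threshold constant}

The \emph{work} needed to grow a droplet $D$ into a droplet $D'\supseteq D$ is
\[W(D,D')=\cE_s(D')-\inf_{D\subseteq E\subseteq D'}\cE_s(E)=\sup_{E\supseteq D}\big(\cE_s(E\cup D')-\cE_s(E)\big)\ge0,\]
where $E$ ranges over droplets. The two expressions agree by submodularity. For droplets $A$ and $D\subseteq D'\subseteq D''$, the second expression gives
\begin{equation}\label{eq:work}
W(D\cup A,D'\cup A)\le W(D,D'),\qquad W(D,D'')\le W(D,D')+W(D',D'').
\end{equation}

\begin{definition}\label{def:lambda}
A \emph{$\gamma$-chain} $\cD$ is a sequence of droplets $\varnothing=D_0\subseteq\dots\subseteq D_n$ with $|D_i\setminus D_{i-1}|\le\gamma$ for all $i$. Given a catalyst $s$ and $\lambda>0$, set
\[\cW_\lambda(\cD)=\max\Big\{\sum_{l=1}^r\big(W(D_{i_{l-1}},D_{i_l})-\lambda\big):r\ge0,\ 0=i_0<\dots<i_r\le n\Big\}.\]
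The chain \emph{escapes} if $s$ vanishes outside some closed cube and $D_n$ contains a translate of $B$ disjoint from that cube. Let $\lambda(\gamma)$ be the infimum of the $\lambda$ for which some catalyst and some escaping $\gamma$-chain satisfy
\[\cK(s)+\cW_\lambda(\cD)\le d\lambda.\]
The sharp threshold constant is $\lambda_c=\sup_{\gamma>0}\lambda(\gamma)$.
\end{definition}

In words, each barrier met along the chain can be attempted $e^{\lambda N}$ times, so only its excess over $\lambda$ is paid. We will often prolong a chain by adding droplets $A_1,A_2,\dots$ one after another. By \eqref{eq:work},
\begin{equation}\label{eq:prolong}
\text{this increases $\cW_\lambda$ by at most }\sum\nolimits_jW(\varnothing,A_j).
\end{equation}

\begin{proposition}\label{prop:finite}
We have $0<\lambda_c\le E_c/(d+1)$, where $E_c=\max_{r>0}\cE_0(rB)$.
\end{proposition}
\begin{proof}
Take $s=0$ and $D_i=(i/n)B$. The function $\psi(r)=\cE_0(rB)=m^*|B|(r^{d-1}-2r^d)$ is unimodal, and the Wulff inequality gives $W(rB,r'B)=\psi(r')-\min_{[r,r']}\psi$. Hence $\cW_\lambda\le(E_c-\lambda)_+$, which proves the upper bound.

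If $\cK(s)+\cW_\lambda(\cD)\le d\lambda$, then $\cE_s(D_i)\le(d+1)\lambda$ for all $i$. By \eqref{eq:coercive}, $\cF_0(D_i)/2-2m^*|D_i|\le C\lambda$. For small $\gamma$, an escaping $\gamma$-chain has a term with $16^{-d}\le|D_i|/|B|\le8^{-d}$. For this term, the Wulff inequality bounds the left-hand side below by a positive constant.
\end{proof}

\section{Limits of rare environments}\label{sec:env}

We show that environments of probability $e^{-O(N)}$ are described by catalysts, and that every catalyst we need occurs at its nominal cost. We work with sequences $h=h_k\to0$ and deterministic environments $J_k$, and often omit $k$.

\subsection{Tight sequences}

Since $\cX$ is compact, any sequence of laws on configurations has a subsequence along which the profile satisfies a large deviation principle with speed $N$ \cite[Lemma~4.1.23]{DZ}. We pass to such subsequences freely and speak of the \emph{rate function} of the sequence.

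We call $(h_k,J_k)$ \emph{tight} if the last assertion of Theorem~\ref{th:wouts} holds along it, without the expectation $\E$. A sequence of laws is \emph{tame} in a region $V$ if its marginal on $V_h$ has a density with second moment $e^{O(N)}$ with respect to $\mu^-_{V_h,0}$. Changing $O(N)$ couplings, fixing $O(N)$ spins or adding a field of $\ell^1$ norm $O(N)$ multiplies probabilities by at most $e^{O(N)}$. So, along a tight sequence, the Cauchy--Schwarz inequality yields the following.
\begin{enumerate}[label=(T)]
\item If a tame sequence has rate function $I$, then for each $M<\infty$ the functions with $I\le M$ agree on $V$ with indicators of droplets of bounded perimeter.
\end{enumerate}

\begin{lemma}\label{lem:tame}
A sequence which is sub-Gibbs in $V_h$ and dominates a sequence tame in $V$ is itself tame in $V$.
\end{lemma}
\begin{proof}
Let $f$ and $f'$ be the densities of the two marginals with respect to $\mu=\mu^+_{V_h,h}$. The function $f$ is non-increasing, so the domination gives $\mu(f^2)\le\mu(ff')$. Hence $\mu(f^2)\le\mu(f'^2)$.
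\end{proof}

We discretise a droplet $E$ by setting $\zeta^E_x=+1$ if $h(x+\omega)\in E$ and $\zeta_x^E=-1$ otherwise, where $\omega\in[0,1)^d$. On average over $\omega$, the rescaled $L^1$ error is $O(h)$. Moreover, for a closed set $A$, the average number of broken edges meeting $A_h$ is at most $N(C\Per(E;A)+o(1))$. We always choose $\omega$ so that these bounds hold, up to a constant factor, for the sets under consideration.

\begin{lemma}[Pinning]\label{lem:pin}
Consider a tight sequence, a region $V$ and $K>0$. Suppose that $\zeta^E$ has at most $PN$ broken edges in $V_h$ and that $\|\phi\|_1\le PN$. Let $\bar u$ be a limit point of the mean profile on $V$ under the field $Kh\zeta^E+\phi$ on $V_h$. Then $\|\bar u-\1_E\|_{L^1(V)}\le CP/K$.
\end{lemma}
\begin{proof}
Cut $V$ by a grid of mesh $\delta$. In zero field, symmetry and the FKG inequality show that all cells have non-negative magnetisation with probability bounded away from zero. A set of bounded perimeter which fills at least half of each cell misses a volume $O(\delta)$ of $V$, by the relative isoperimetric inequality. Using (T) and letting $\delta\to0$, we get
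\[\log Z_{V_h}(Kh)-\log Z_{V_h}(0)\ge N(Km^*|V|-o(1)).\]
The function $\Psi(K)=\log Z_{V_h}(Kh\zeta^E+\phi)$ is convex. By \eqref{eq:glue}, $\Phi_{V_h}(Kh\zeta^E)\le2\beta PN$. Therefore
\[K\Psi'(K)\ge\Psi(K)-\Psi(0)\ge N(Km^*|V|-CP-o(1)).\]
By (T), $0\le\bar u\le1$. Hence $N^{-1}\Psi'(K)\to m^*|V|-2m^*\|\bar u-\1_E\|_{L^1(V)}$ along the subsequence defining $\bar u$.
\end{proof}

\subsection{The limiting surface energy}

We compare two ways of forcing an interface, by a boundary condition and by a field:
\[T_h(b)=N^{-1}T(b/h),\qquad S_h(E,K;V)=N^{-1}\Phi_{V_h}(Kh\zeta^E).\]
The second is non-decreasing in $K$ and super-additive over disjoint regions.

Given a small $\delta$ and a box $b$ of side $r$, let $b^+$ be the concentric box of side $(1+\delta)r$. We call $b$ \emph{$\delta$-adapted} to $E$ if $r\le\delta$ and
\begin{gather*}
|(E\triangle\mathbb H_b)\cap b^+|\le\delta^3r^d,\\
(1-\delta)r^{d-1}\le\cH(\partial^*E\cap\operatorname{int}b)\le\cH(\partial^*E\cap b^+)\le(1+\delta)^dr^{d-1}.
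\end{gather*}
A \emph{$\delta$-cover} of $E$ is a finite family of $\delta$-adapted boxes such that the $b_i^+$ are disjoint and $\cH(\partial^*E\setminus\bigcup b_i^+)\le\delta$.

\begin{lemma}\label{lem:compare}
Let $E$ be a droplet.
\begin{enumerate}
\item Let $(b_i)$ be a $\delta$-cover of $E$. If $h$ is small enough, then for all $J$, $K$ and regions $V$,
\[S_h(E,K;V)\le\sum_{i:\,b_i\cap V\ne\varnothing}T_h(b_i)+C_E(1+K)\delta.\]
\item Let $b$ be $\delta$-adapted to $E$, with side $r$, and let $K\ge1/(\delta^2r)$. Along a tight sequence,
\[T_h(b)\le S_h(E,K;b)+C\delta r^{d-1}+o(1).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Fubini's theorem, there is a concentric box $b_i'$ strictly between $b_i$ and $b_i^+$ on whose boundary the traces of $E$ and $\mathbb H_{b_i}$ differ on an area at most $C\delta^2r_{b_i}^{d-1}$. Let $E'$ equal $\mathbb H_{b_i}$ in each $b_i'$ and $E$ elsewhere. Its perimeter outside the interiors of the $b_i$ is at most $C_E\delta$, and $|E\triangle E'|+\sum|b_i|\le C_E\delta$. Replacing $\zeta^E$ by $\zeta^{E'}$ and removing the field in the $b_i$ changes $S_h$ by at most $C_EK\delta$. Now apply \eqref{eq:glue}. The shift $\omega$ affects only $O(h^{2-d})$ boundary spins of each box.

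(2) We may take $K=1/(\delta^2r)$. Let $g$ be the field $Kh$ on $\mathbb H_b$ and $-Kh$ on its complement. Then $N^{-1}\Phi_{b_h}(g)\le S_h(E,K;b)+C\delta r^{d-1}+o(1)$.

Delete the boundary edges of $b_h$ within distance $\delta r/h$ of the middle plane. The remaining boundary condition is a field $\phi^+-\phi^-$, where $\phi^\pm\ge0$ are supported on opposite sides. By monotonicity,
\[NT_h(b)\le\Phi_{b_h}(g+\phi^+-\phi^-)+C\delta r^{d-1}N.\]
To remove $\phi^+$, apply Lemma~\ref{lem:section} to the fields $g-\phi^-\le|g|+\phi^-$ with $\phi=\phi^+$. There are at least $\delta r/(2h)$ disjoint choices of $\Gamma$, namely unit layers between the middle plane and the support of $\phi^+$. On the plus half of $b$, Lemma~\ref{lem:pin} shows that both mean profiles are asymptotically within $Cr^{d-1}/K$ of $1$ in $L^1$. Averaging over $\Gamma$, we find that removing $\phi^+$ lowers $N^{-1}\Phi$ by at most
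\[\frac{Cr^{d-1}}{K\delta r}+o(1)=C\delta r^{d-1}+o(1).\]
After a global spin flip, $\phi^-$ is removed in the same way.
\end{proof}

Boxes \emph{shrink to} $(x,\nu)$ if $r_b\to0$, $|x_b-x|/r_b\to0$ and $\nu_b\to\nu$. Let $\Gamma$ be rectifiable with $\cH(\Gamma)<\infty$, and let $f$ be integrable on $\Gamma$. For almost every $x\in\Gamma$, boxes shrinking to $(x,\nu_\Gamma(x))$ satisfy
\[r_b^{1-d}\cH(\Gamma\cap b)\to1,\qquad r_b^{1-d}\int_{\Gamma\cap b^+}|f-f(x)|\,d\cH\to0.\]
If $\Gamma=\partial^*E$, they are eventually $\delta$-adapted to $E$. Suppose that such a sequence is given for almost every $x$. Vitali's theorem \cite[Theorem~1.10]{F} then provides finitely many boxes $b_i$, attached to points $x_i$ and as far along their sequences as we wish, such that the $b_i^+$ are disjoint and cover all but an arbitrarily small part of $\Gamma$. In particular, we can arrange that $\sum_if(x_i)r_{b_i}^{d-1}=\int_\Gamma f\,d\cH+O(\delta)$ for finitely many prescribed $f$. We call this a \emph{Vitali family}.

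Fix a countable dense family $\mathfrak B$ of boxes, closed under reversing the normal.

\begin{definition}[Convergence to a catalyst]
Suppose that a tight sequence has limits $T_\infty(b)=\lim_kT_h(b)$ for all $b\in\mathfrak B$. Let $\theta(x,\nu)$ be the lower limit of $r_b^{1-d}T_\infty(b)$ over boxes of $\mathfrak B$ shrinking to $(x,\nu)$. This function is bounded, Borel and even in $\nu$. The sequence \emph{converges to the catalyst $s$} if, on every rectifiable set $\Gamma$, we have $\theta(x,\nu_\Gamma)=\tau(\nu_\Gamma)-s(x)$ almost everywhere.
\end{definition}

For such a sequence, a droplet $E$ and a cube $Q\Supset E$, we have
\begin{equation}\label{eq:repr}
\lim_{K\to\infty}\limsup_{k\to\infty}|S_h(E,K;Q)-\cF_s(E)|=0.
\end{equation}
Indeed, a Vitali family of boxes realising the lower limit is a $\delta$-cover with $\sum T_\infty(b_i)=\cF_s(E)+O(\delta)$. Lemma~\ref{lem:compare}(1), with $\delta\to0$ at fixed $K$, gives the upper bound. Lemma~\ref{lem:compare}(2) and super-additivity, with $K\to\infty$ and then $\delta\to0$, give the lower bound.

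\subsection{The probability of a catalyst}

\begin{proposition}[Extraction]\label{prop:extract}
Let $\cA_k$ be sets of environments with $\P(\cA_k)\ge e^{-(a+o(1))N}$. Along a subsequence, there are $J_k\in\cA_k$ converging to a catalyst $s$ with $\cK(s)\le a$.
\end{proposition}
\begin{proof}
Consider the following countably many sequences of events.
\begin{itemize}
\item $\mu^-_{Q_h,0}(u_h\notin\cO)>e^{-MN}$. Here $n$ and $M$ are integers, $P$ is given by Theorem~\ref{th:wouts} for $M+a+1$, and $\cO$ runs over a countable basis of the corresponding open sets.
\item $T_h(b)>(\tau(\nu_b)+\e)r_b^{d-1}$, for $b\in\mathfrak B$ and rational $\e>0$.
\item $T_h(b_i)\le\theta_ir_{b_i}^{d-1}$ for all $i$. Here the $b_i\in\mathfrak B$ are finitely many disjoint boxes, and the $\theta_i$ are rationals with $\sum r_{b_i}^{d-1}\cI(\nu_{b_i},\theta_i)>a$.
\end{itemize}
Each has probability $o(\P(\cA_k))$, by Markov's inequality, Proposition~\ref{prop:tension} and independence. We can therefore choose $J_k\in\cA_k$ so that each occurs for only finitely many $k$. The sequence is tight. Along a subsequence the limits $T_\infty$ exist, and $\theta(x,\nu)\le\tau(\nu)$.

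Let $\Gamma$ be rectifiable with finite measure, and let $f=\min(M,\cI(\nu_\Gamma,\theta(x,\nu_\Gamma)))$. By lower semicontinuity of $\cI$, there are a Vitali family in $\mathfrak B$ and rationals $\theta_i>r_{b_i}^{1-d}T_\infty(b_i)$ with $\cI(\nu_{b_i},\theta_i)\ge f(x_i)-\delta$. Since events of the third kind were excluded, $\int_\Gamma f\,d\cH\le a+O(\delta)$. It follows that
\[\int_\Gamma\cI(\nu_\Gamma,\theta(x,\nu_\Gamma))\,d\cH\le a\]
for every rectifiable $\Gamma$. Taking a countable union, we find a rectifiable $\Sigma$ maximising this integral. On any other rectifiable set, the integrand vanishes almost everywhere outside $\Sigma$, so $\theta=\tau$ there by Proposition~\ref{prop:tension}(3). Set $s=(\tau(\nu_\Sigma)-\theta(\cdot,\nu_\Sigma))\1_\Sigma$.
\end{proof}

In the other direction, an unintended weak surface could create a trap. The point of the next proposition is that any such surface would cost strictly more.

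\begin{proposition}[Realisation]\label{prop:realise}
Let $s$ be a catalyst vanishing outside $\Gamma=\bigcup_j\partial^*D_j$, where $(D_j)$ is a chain. There are $R$ and events $\cA_h$, depending only on the couplings in $([-R,R]^d)_h$, such that:
\begin{enumerate}
\item $\P(\cA_h)\ge e^{-(\cK(s)+o(1))N}$;
\item if $\cA_k'\subseteq\cA_{h_k}$ and $\inf_k\P(\cA_k'\mid\cA_{h_k})>0$, then along a subsequence some $J_k\in\cA_k'$ converge to $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
The droplets are nested, so their outer normals agree almost everywhere on common parts of the boundaries. Let $\theta=\tau(\nu_\Gamma)-s$. For each $\delta$, take a Vitali family of boxes with centres $x_i\in\Gamma$ and normals $\nu_\Gamma(x_i)$, for the functions $\cI(\nu_\Gamma,\theta)$, $\1_{\partial^*D_j}$ and $\theta\1_{\partial^*D_j}$. We can arrange that the boxes with $x_i\in\partial^*D_j$ form a $\delta$-cover of $D_j$. Consider the event
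\[T_h(b_i)\le(\theta(x_i)+\delta)r_{b_i}^{d-1}\quad\text{for all }i.\]
For small $h$, it has probability at least $e^{-(\cK(s)+O(\delta))N}$. Define $\cA_h$ by letting $\delta\to0$ slowly enough with $h$. This gives (1).

By Lemma~\ref{lem:compare}(1), on these events
\[\limsup_{h\to0}S_h(D_j,K;b)\le\int_{\partial^*D_j\cap b}\theta\,d\cH\]
for every $j$, $K$ and box $b$. Proposition~\ref{prop:extract} gives $J_k\in\cA_k'$ converging to some $s'$ with $\cK(s')\le\cK(s)$. Applying Lemma~\ref{lem:compare}(2) to boxes shrinking to points of $\partial^*D_j$, we get $s'\ge s$ almost everywhere. By convexity and positivity, $\cI(\nu,\cdot)$ is strictly decreasing below $\tau(\nu)$ wherever it is finite. Hence $s'=s$ almost everywhere.
\end{proof}

\subsection{Rate functions near a catalyst}

In this subsection, $(h_k,J_k)$ converges to $s$.

\begin{proposition}[Local energy differences]\label{prop:local}
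Let $V$ be a region, and let $E\subseteq F$ be droplets with $F\setminus E\Subset V$. Let $u,u'\in\cX$ agree outside $V$ and equal $\1_E,\1_F$ on $V$. Let $\rho_k$ have rate function $I$.
\begin{enumerate}
\item If $\rho_k$ is Gibbs in $V_h$, then $I(u')\le I(u)+\cE_s(F)-\cE_s(E)$.
\item If $\rho_k$ is sub-Gibbs in $V_h$ and tame in $V$, then $I(u')\ge I(u)+\cE_s(F)-\cE_s(E)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Use the same shift for $\zeta^E\le\zeta^F$, and set
\[\Delta^\xi_a=N^{-1}\log\frac{Z^\xi_{V_h}(ah+Kh\zeta^F)}{Z^\xi_{V_h}(ah+Kh\zeta^E)}.\]
We claim that $\Delta_1^\xi\to\cE_s(E)-\cE_s(F)$ uniformly in $\xi$, as $k\to\infty$ and then $K\to\infty$. Differentiating in $a$ and using Lemma~\ref{lem:pin} gives $\Delta_1^\xi-\Delta^\xi_0\to2m^*|F\setminus E|$. By the FKG inequality, $\Delta^-_0\le\Delta_0^\xi\le\Delta^+_0$. There are order $1/h$ disjoint layers separating $F\setminus E$ from the boundary of $V$. Averaging Lemma~\ref{lem:section} over them and using Lemma~\ref{lem:pin} gives $\Delta^+_0-\Delta^-_0=O(1/K)+o(1)$. Finally, take a cube $Q\Supset V\cup F$. Conditioning on the spins in $Q_h\setminus V_h$ shows that $S_h(E,K;Q)-S_h(F,K;Q)$ lies in $[\Delta^-_0,\Delta^+_0]$. The claim now follows from \eqref{eq:repr}.

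Let $\chi\ge0$ be a continuous function of the profile outside $V$ which vanishes exactly when that profile equals $u$ there. Set
\[Y_E=\rho_k\Big[\exp\Big(Kh\sum_{x\in V_h}\zeta^E_x\sigma_x-KN\chi(u_h)\Big)\Big],\]
and define $Y_F$ likewise. The spins outside $V_h$ determine $\chi(u_h)$ up to $o(1)$. Conditioning on them, we obtain $N^{-1}\log(Y_F/Y_E)\ge\min_\xi\Delta_1^\xi-o(1)$ in case (1). In case (2), the FKG inequality gives $N^{-1}\log(Y_F/Y_E)\le\max_\xi\Delta^\xi_1+o(1)$.

In both cases the sequence is tame. By (T) and Varadhan's lemma,
\[N^{-1}\log Y_E\to Km^*|V|-\inf_v\big(I(v)+2m^*K\|v-\1_E\|_{L^1(V)}+K\chi(v)\big).\]
By compactness and lower semicontinuity, the infimum increases to $I(u)$ as $K\to\infty$. The same holds for $Y_F$ and $u'$.
\end{proof}

It is convenient to replace the minus configuration by a tame initial law. In the \emph{grid law} of mesh $\kappa$, the spins with a coordinate divisible by $\lfloor\kappa/h\rfloor$ equal $-1$, and each remaining cell $A$ independently has law $\mu^-_{A,0}$. This law and its translates are sub-Gibbs in every finite set and tame in every region.

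\begin{lemma}\label{lem:grid}
Let $I_0$ be the rate function of a sequence of translates of the grid law. If $I_0(u)<\infty$, then $u=\1_E$ with $|E|\le C\kappa(I_0(u)+\cK(s))$.
\end{lemma}
\begin{proof}
By (T), $u=\1_E$. We may assume that the rescaled grids converge. Let $V$ be a finite union of limiting cells $A_i$, and let $Q\Supset V$ be a cube. Define $Y_E$ as above with $\chi=0$. A minus boundary condition is an infinite negative field, so independence and the monotonicity of $\Phi$ give
\[N^{-1}\log(Y_\varnothing/Y_E)\ge\sum_iS_h(E\cap A_i,K;Q)-o(1).\]
The left-hand side is at most $I_0(u)+o(1)$. Hence $\sum_i\cF_s(E\cap A_i)\le I_0(u)$ by \eqref{eq:repr}. A point lies in at most two of the sets $\partial^*(E\cap A_i)$. So \eqref{eq:coercive} gives $\sum_i\cF_0(E\cap A_i)\le C(I_0(u)+\cK(s))$. Finally, $|E\cap A_i|\le C\kappa\cF_0(E\cap A_i)$.
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

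Write $m(t)=\E\mathbf E\sigma_t(0)$. The aim of this section is the following.

\begin{theorem}\label{th:upper}
If $\lambda>\lambda_c$, then $\liminf_{h\to0}m(e^{\lambda N})\ge m^*$.
\end{theorem}

Fix $\e>0$ and let $\gamma=\gamma_\e$ be given by Lemma~\ref{lem:fast}.

\subsection{Lower bound on the probability of growth}

A droplet of small volume may have a large closure, so we begin with an approximation.

\begin{lemma}\label{lem:approx}
For every droplet $H$ and $\delta>0$, there is a droplet $H'\subseteq H$ with $|\overline{H'}|\le|H|+\delta$ and $\Per(H\setminus H')\le\delta$.
\end{lemma}
\begin{proof}
Take a compact $A\subseteq\partial^*H$ with $\cH(\partial^*H\setminus A)\le\delta/3$, and let $O_r$ be its open $r$-neighbourhood. Fix $r_0$ with $|O_{2r_0}|\le\delta/2$. Take smooth bounded sets $H_j\to H$ in $L^1$ with $\Per(H_j)\to\Per(H)$. Then $\limsup_j\Per(H_j;O_{r_0}^c)\le\delta/3$. By the coarea formula, for some $r\in(r_0,2r_0)$ the set $H\setminus H_j$ meets $\partial O_r$ in an area at most $|H\setminus H_j|/r_0$. For large $j$, take $H'=H\cap(H_j\cup O_r)$.
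\end{proof}

Let $R^S_t$ denote the dynamics in $S$ run for an independent exponential time of mean $t$. For a rate function $I$, set $\hat I(u)=\min_{v\ge u}I(v)$, which is lower semicontinuous. Let $u^D$ equal $1$ on $D$ and $u$ elsewhere.

\begin{proposition}[One step]\label{prop:step}
Let $(h_k,J_k)$ converge to $s$, let $Q$ be a cube and $\lambda>0$. Let $\rho_k$ be sub-Gibbs in $Q_h$, and let $I$ be the rate function of $\pi_k=\rho_kR^{Q_h}_t$, where $t=e^{(\lambda+\e)N}$. Call $u$ \emph{settled} if $I(u)<\hat I(u)+\lambda$.

Let $u$ be settled and let $D\Subset Q$ be a droplet. Then $u=\1_E$ near $\overline D$ for some droplet $E$. If $|D\setminus E|\le\gamma$, then
\[\min\big(I(u^D),\hat I(u^D)+\lambda\big)\le I(u)+\cE_s(E\cup D)-\cE_s(E).\]
\end{proposition}
\begin{proof}
Let $V\subseteq Q$ be a region with $|V|\le3\gamma$. Let $\pi^V=\pi P_\infty^{V_h}$, with rate function $I_V$, and put $t_0=e^{\e N}$. For an increasing event $A$, Lemmas~\ref{lem:censor} and~\ref{lem:fast} give
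\[\pi(A)\le\pi^V(A)\le\pi P^{Q_h}_{t_0}(A)+e^{-N^2}\le e^{t_0/t}\pi(A)+e^{-N^2}.\]
Thus, for increasing events $A'\subseteq A$,
\[|\pi(A\setminus A')-\pi^V(A\setminus A')|\le2e^{-\lambda N}\pi(A)+e^{-N^2}.\]
Given $v\in\cX$, $\eta>0$ and finitely many dyadic cubes $U$, let $A$ be the event that $\int_U(u_h-v)>-\eta$ for all of them. Let $A'$ further require $\int_U(u_h-v)\ge\eta$ for one of them. The sets $A\setminus A'$ form a basis of neighbourhoods of $v$, and the closures of the sets $A$ decrease to $\{v':v'\ge v\}$. Consequently,
\begin{equation}\label{eq:same}
\min(I,\hat I+\lambda)=\min(I_V,\hat I+\lambda).
\end{equation}

Since $u$ is settled, $I_V(u)=I(u)<\infty$. The law $\pi^V$ is Gibbs in $V_h$, so (T) applied to small cubes proves the first assertion. Apply Lemma~\ref{lem:approx} to $H=D\setminus E$, and choose $V\Supset H'$ with $|V|\le3\gamma$ on which $u=\1_E$. Proposition~\ref{prop:local}(1) and \eqref{eq:same} give the desired inequality with $H'$ in place of $D$. As $\delta\to0$, we have $\cE_s(E\cup H')\to\cE_s(E\cup D)$, and we conclude by lower semicontinuity.
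\end{proof}

Iterating this estimate produces the functional $\cW_\lambda$.

\begin{proposition}[Critical growth]\label{prop:critical}
In the setting of Proposition~\ref{prop:step}, suppose that $\rho_k$ is tame in $Q$. Let $\cD$ be a $\gamma$-chain with $D_n\Subset Q$, and let $B'\subseteq D_n$ be a droplet with $W(\varnothing,B')=0$. Then some $u$ with $u\ge1$ on $B'$ satisfies $I(u)\le\cW_\lambda(\cD)$.
\end{proposition}
\begin{proof}
Let $a_i=\min\{I(u):u\ge1\text{ on }D_i\}$, so that $a_0=0$. Start from $i=0$. As long as there is $j>i$ with
\begin{equation}\label{eq:jump}
a_j\le a_i+W(D_i,D_j)-\lambda,
\end{equation}
replace $i$ by $j$. We end at an index $i$ with $a_i\le\cW_\lambda(\cD)$. Let $u$ attain $a_i$. Then $I(u)=\hat I(u)$, so $u$ is settled and equals some $\1_E$ near $\overline{D_n}$.

We claim that, for all $j\ge i$, the function $u^{D_j}$ is settled and
\[I(u^{D_j})\le I(u)+\cE_s(E\cup D_j)-\cE_s(E).\]
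If this holds for $j-1$, then Proposition~\ref{prop:step} bounds $\min(I(u^{D_j}),\hat I(u^{D_j})+\lambda)$ by the right-hand side, which is at most $a_i+W(D_i,D_j)$. The second term of the minimum cannot satisfy this bound, since \eqref{eq:jump} fails. This proves the claim.

By Lemmas~\ref{lem:censor} and~\ref{lem:tame}, $\pi_k$ is sub-Gibbs and tame. Proposition~\ref{prop:local}(2) now gives
\begin{align*}
I(u^{B'})&\le I(u^{D_n})+\cE_s(E\cup B')-\cE_s(E\cup D_n)\\
&\le I(u)+\cE_s(E\cup B')-\cE_s(E)\le a_i.\qedhere
\end{align*}
\end{proof}

\subsection{Supercritical growth}

A droplet that has left its catalyst must still travel an exponentially long distance. Fix $L$ with $B\subset(-L/4,L/4)^d$, and fix $\eta\in(0,\gamma)$, a small $q>0$ and $M>0$. Let $Q^\circ=[-3L/2,3L/2]^d$ and
\[G=\Big\{u:\int_B(1-u)\le\eta\Big\},\qquad G'=\Big\{u:\max_{|z|_\infty\le L}\int_{z+B}(1-u)<\eta\Big\}.\]
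Both sets are increasing, $G$ is closed and $G'\subseteq G$ is open. For $y\in\Z^d$, let $\Lambda_y$, $\cG_y$ and $\cG_y'$ be the translates by $\lfloor L/h\rfloor y$ of $Q^\circ_h$, $\{u_h\in G\}$ and $\{u_h\in G'\}$. Then $\cG_y'\subseteq\cG_x$ if $|x-y|_\infty\le1$. Otherwise, $\cG_x$ does not depend on the spins in $\Lambda_y$. We write $\cG_X=\bigcup_{x\in X}\cG_x$.

Let $t_1=e^{2\e N}$. Call $y$ \emph{good} if, for every $\rho$ that is sub-Gibbs in $\Lambda_y$, the law $\pi=\rho R^{\Lambda_y}_{t_1}$ satisfies
\[\pi(\cG_y\setminus\cG_y')\le q\,\pi(\cG'_y)+e^{-MN}.\]
This depends only on the couplings of the edges meeting $\Lambda_y$.

\begin{lemma}\label{lem:good}
We have $\P(0\text{ is good})\to1$ as $h\to0$.
\end{lemma}
\begin{proof}
Otherwise, Proposition~\ref{prop:extract} with $a=0$ gives environments converging to $s=0$, and laws $\pi_k$ violating the inequality. Their rate function satisfies $\min_{G\setminus G'}I\le\min(M,\inf_{G'}I)$. So $I$ has a finite minimum on $G$, attained at some $u\notin G'$. This $u$ is settled.

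Suppose that $0<\int_{z+B}(1-u)\le\gamma$ for some $|z|_\infty\le L$. Then Proposition~\ref{prop:step} and \eqref{eq:B} give $\hat I(u^{z+B})<I(u)$, contradicting minimality. The integral is non-negative, continuous in $z$ and at most $\eta$ for $z=0$. It therefore vanishes for all $|z|_\infty\le L$, contradicting $u\notin G'$.
\end{proof}

Suppose that $0$ is good. Let $X_j$ be the set of sites joined to $0$ by a path of good sites with at most $j$ steps, each of $\ell^\infty$ length one. Set $X_{-1}=\varnothing$. Let $\rho_t$ be the law of the dynamics started from minus in a finite volume containing all the blocks considered.

\begin{lemma}[Transport]\label{lem:transport}
Let $t_2=4^dN^2t_1$. For small $h$, all $t$ and all $n\ge1$,
\[\rho_{t+2nt_2}(\cG_0)\ge\rho_t(\cG_{X_n})-Cq-Cn^{d+1}e^{-MN}.\]
\end{lemma}
\begin{proof}
Split $X_{j+1}\setminus X_j$ into its $4^d$ residue classes modulo $4$. Let $Y$ be one class, let $X\supseteq X_j$ and $Z=X_{j-1}$. Put $\pi=\rho_t\prod_{y\in Y}R^{\Lambda_y}_{t_1}$, noting that these kernels commute. The event
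\[A_y=\cG_Z^c\cap\bigcap_{y'\in Y\setminus\{y\}}(\cG'_{y'})^c\]
does not depend on the spins in $\Lambda_y$, so we may apply the definition of a good site conditionally on it. The events $\cG'_y\cap A_y$ are disjoint subsets of $\cG_X\setminus\cG_Z$. Hence
\[\pi(\cG_Y\setminus\cG_X)\le\sum_{y\in Y}\pi\big((\cG_y\setminus\cG_y')\cap A_y\big)\le q\,\pi(\cG_X\setminus\cG_Z)+|Y|e^{-MN}.\]
By Lemma~\ref{lem:censor}, $\rho_t(A)\le\pi(A)\le\rho_{t+N^2t_1}(A)+|Y|e^{-N^2}$ for increasing $A$. Therefore
\[(1+q)\rho_{t+N^2t_1}(\cG_X)\ge\rho_t(\cG_{X\cup Y})+q\rho_t(\cG_Z)-2|Y|e^{-MN}.\]
Remove the classes one after another. With $a_j(t)=\rho_t(\cG_{X_j})$ and $1-q'=(1+q)^{-4^d}$, we get
\[a_j(t+t_2)\ge(1-q')a_{j+1}(t)+q'a_{j-1}(t)-C(j+1)^de^{-MN}.\]
Iterate this $2n$ times. A walk from $0$ that steps up with probability $1-q'$, and down otherwise, stays non-negative and is at least $n$ after $2n$ steps with probability at least $1-Cq$.
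\end{proof}

\subsection{Proof of Theorem~\ref{th:upper}}

Choose $\e$ with $\lambda_c+6\e<\lambda$, and set $\lambda_1=\lambda_c+\e$ and $M=(d+2)\lambda$. Take a catalyst $s$ and an escaping $\gamma$-chain $\cD$ with $\cK(s)+\cW_{\lambda_1}(\cD)\le d\lambda_1$. Restricting $s$ to $\bigcup\partial^*D_j$ leaves each $\cE_s(D_j)$ unchanged and does not lower any energy. It therefore increases neither $\cK$ nor $\cW_{\lambda_1}$. We make this restriction, write $w=\cW_{\lambda_1}(\cD)$, and take $R$ and $\cA_h$ from Proposition~\ref{prop:realise}.

Let $X\subset\Z^d$ be a fixed cube such that the goodness of sites outside $X$ does not depend on the couplings in $([-R,R]^d)_h$. Fix $y_0\notin X$. Slide the final translate of $B$ in small steps to $Ly_0+B$, avoiding the cube that carries $s$. This is possible if $y_0$ is far enough away. By \eqref{eq:B} and \eqref{eq:prolong}, it prolongs $\cD$ at no cost. Let $Q$ be a cube containing $[-R,R]^d$ and the prolonged chain in its interior.

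Call an environment \emph{active} if the dynamics in $Q_h$, with minus initial and boundary conditions, satisfies $\cG_{y_0}$ at time $t_3=e^{(\lambda_1+2\e)N}$ with probability at least $e^{-(w+\e)N}$. We claim that
\begin{equation}\label{eq:active}
\P(\text{active}\mid\cA_h)\to1.
\end{equation}
Let $\rho$ be the grid law of mesh $\gamma^{1/d}$, with its cells intersected with $Q_h$. By Lemmas~\ref{lem:censor} and~\ref{lem:fast}, the law at time $e^{\e N}$ dominates $\rho$ up to an error $O(e^{-N^2})$. With the same error, the law at time $t_3$ dominates $\rho R^{Q_h}_t$ for $t=e^{(\lambda_1+\e)N}$. By Proposition~\ref{prop:critical}, any sequence of environments converging to $s$ is eventually active. Proposition~\ref{prop:realise}(2) then implies \eqref{eq:active}.

Let $n=\lceil t_3\rceil$. Consider the translates of this construction by $\lfloor L/h\rfloor x$, where $n\le|x|_\infty\le2n$ and $x$ lies in a sublattice of large fixed spacing. The number of translates in which $\cA_h$ occurs is binomial, with mean at least $e^{(w+3\e)N}$.

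Conditionally on $\cA_h$ occurring at $x$, we have $x+y_0\in X_{\lceil Nn\rceil}$ with probability $1-o(1)$, uniformly in $x$. To see this, resample the couplings in the translate of $([-R,R]^d)_h$. The good sites then form a finite-range dependent percolation of density $1-o(1)$, by Lemma~\ref{lem:good}. By \cite{LSS} and the chemical distance bound of \cite{AnP}, with probability $1-o(1)$ a good path of length at most $Nn/2$ joins $0$ to $x+y_0$. With probability $1-o(1)$, all sites at $\ell^\infty$ distance one from $x+X$ are good too. We can then reroute the path around $x+X$, after which it is also good in the original environment.

By \eqref{eq:active} and Markov's inequality, with $\P$-probability $1-o(1)$ there are at least $e^{(w+2\e)N}$ active translates with $x+y_0\in X_{\lceil Nn\rceil}$. If all updates outside these translates of $Q_h$ are censored, they evolve independently. Hence $\rho_{t_3}(\cG_{X_{\lceil Nn\rceil}})\to1$. Since $t_3+2\lceil Nn\rceil t_2\le e^{\lambda N}$, Lemma~\ref{lem:transport} gives $\rho_{e^{\lambda N}}(\cG_0)\ge1-Cq-o(1)$.

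The infinite-volume dynamics dominates $\rho_t$, and its averaged law is translation invariant. Thus $\liminf m(e^{\lambda N})\ge m^*-C(\eta+q)$, and $\eta$ and $q$ are arbitrarily small.\qed

\section{Proof of the lower bound}\label{sec:lower}

\begin{theorem}\label{th:lower}
If $0<\lambda<\lambda_c$, then $\limsup_{h\to0}m(e^{\lambda N})\le-m^*$.
\end{theorem}

We will rearrange any history that produces a large droplet into a chain. We first check that such a chain can be made to escape at little extra cost.

\subsection{Truncating the variational problem}

\begin{lemma}[Extension]\label{lem:extend}
For $0<\lambda_1<\lambda_2$ and $\gamma>0$, there is $v>\gamma$ with the following property. If a catalyst $s$ and a $\gamma$-chain $\cD$ satisfy $|D_n|\ge v$ and $\cK(s)+\cW_{\lambda_1}(\cD)\le d\lambda_1$, then $\lambda(2\gamma)\le\lambda_2$.
\end{lemma}

The idea is that a catalyst of bounded cost cannot surround all of a very large droplet. Some piece of the droplet has negative energy and can slide away.

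\begin{proof}
Here constants may depend on $\lambda_1,\lambda_2,\gamma$. We may assume that $s$ has bounded support. Dilate $s$ and $\cD$ by a factor $\alpha>1$ with $\alpha^d\le2$ and $\alpha^{d-1}\lambda_1<\lambda_2$. The cost and surface energies are multiplied by $\alpha^{d-1}$, and volumes by $\alpha^d$. So works are multiplied by at most $\alpha^{d-1}$. Keeping the same notation, we have a $2\gamma$-chain with $\cK(s)+\cW_{\lambda_2}(\cD)<d\lambda_2$.

Before dilation, the last droplet had energy at most $(d+1)\lambda_1$. The new last droplet $F$ therefore satisfies $\cE_s(F)\le C-4\eta|F|$, where $4\eta=2m^*(1-1/\alpha)$. By \eqref{eq:coercive}, $\cE_0(F)\le C-3\eta|F|$. Cut $F$ by a grid of large constant mesh $\ell$. On average over shifts, this adds at most $C|F|/\ell$ to the surface energy. So for some shift, the closed cells $A$ satisfy
\[\sum_A\big(\cE_0(F\cap A)+\eta|F\cap A|\big)\le C-\eta|F|.\]
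Each term is at least $-2m^*\ell^d$. The number of negative terms therefore tends to infinity with $v$.

Call $A$ \emph{dirty} if $\cK(s\1_A)>\delta$, where $\delta$ is a small constant. There are at most $m=C/\delta$ dirty cells. At most $m^2$ cells have a dirty cell in both of their rows in the first two coordinate directions. For large $v$, some cell $A$ with a negative term thus lies in a row without dirty cells. Let $D$ minimise $\cE_0+\eta|\cdot|$ among subsets of $F\cap A$. Then $\cE_0(D)<0$ and
\begin{equation}\label{eq:D}
\cE_0(E)\ge\cE_0(D)+\eta|D\setminus E|\qquad\text{for all droplets }E\subseteq D.
\end{equation}

Slide $D$ along the row, in steps so small that consecutive translates differ by a volume at most $\gamma$. In each translate $z+D$, choose a subset $D_z$ which nearly minimises $\cE_s$. We can ensure that $\cE_s(D_z)\le\cE_0(D)$ and that $W(\varnothing,D_z)$ is as small as we wish. By \eqref{eq:coercive}, $\cF_0(D_z)\le C$, and then $\int_{\partial^*D_z}s\,d\cH\le\eta\gamma$ if $\delta$ is small enough. By \eqref{eq:D}, $|(z+D)\setminus D_z|\le\gamma$. Adding the $D_z$ in turn therefore keeps a $2\gamma$-chain.

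Once far outside a cube carrying $s$, we add exact translates of $D$, which have $W(\varnothing,z+D)=0$ by \eqref{eq:D}. Finitely many of them, moved in small steps, cover all but a volume $\gamma$ of a translate of $B$. Finally, we add that translate. The chain now escapes, and $\cK(s)+\cW_{\lambda_2}\le d\lambda_2$ by \eqref{eq:prolong}.
\end{proof}

\subsection{A growth process}

Fix $0<\lambda<\lambda_c$, and choose $\e,\gamma>0$ with $\lambda+3\e<\lambda(2\gamma)$. Let $v$ be given by Lemma~\ref{lem:extend} for $\lambda_1=\lambda+2\e$ and $\lambda_2=\lambda+3\e$. Choose $\kappa$ so that $C\kappa(d\lambda+\e)\le\gamma$, where $C$ is the constant of Lemma~\ref{lem:grid}. Let $L$ be large depending on all of these, and write $Q(r)=[-r,r]^d$.

Set $t=e^{\lambda N}$, $n=\lceil Nt\rceil$ and $\Lambda=Q(n)\cap\Z^d$. Let $\rho_0$ be the grid law of mesh $\kappa$ on $\Z^d$, and let $\rho_{t'}=\rho_0P^\Lambda_{t'}$.

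\begin{lemma}\label{lem:growth}
There is a process with law $\rho_{t'}$ at each time $t'$ in which spins flip only from $-1$ to $+1$, only in $\Lambda$, and each at rate at most one.
\end{lemma}
\begin{proof}
Condition on the spins outside $\Lambda$. Let $f_{t'}$ be the density of $\rho_{t'}$ with respect to the Gibbs measure $\mu$, and let $c(x,\sigma)$ be the rate of the flip $\sigma\to\sigma^x$. For $\sigma_x=-1$, the net current from $\sigma$ to $\sigma^x$ is
\[\mu(\sigma)c(x,\sigma)\big(f_{t'}(\sigma)-f_{t'}(\sigma^x)\big).\]
It is non-negative by Lemma~\ref{lem:censor}. Perform this flip at rate $c(x,\sigma)(1-f_{t'}(\sigma^x)/f_{t'}(\sigma))$, taken to be zero if $f_{t'}(\sigma)=0$, and never perform the reverse flip. The laws $\rho_{t'}$ solve the forward equation of this time-inhomogeneous chain.
\end{proof}

From now on, $\mathbf P$ refers to this growth process.

\subsection{Upper bound on the probability of growth}

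Consider the closed set
\[\mathcal B=\Big\{u:\int_{Q(L)}u\ge v,\ \int_{Q(2L)}u\le2^{d+1}v\Big\}.\]
Let $\mathcal B_x$ be the event that the profile seen from $x\in\Z^d$ either satisfies $\int_{Q(L)}u\ge v$ at time zero, or visits $\mathcal B$ by time $t$.

\begin{proposition}\label{prop:bound}
For small $h$ and all $x$, we have $\E\mathbf P(\mathcal B_x)\le e^{-(d\lambda+\e)N}$.
\end{proposition}
\begin{proof}
Suppose that this fails along a sequence, and recentre at the corresponding sites. Split the environments according to the integer part of $-\log\mathbf P(\mathcal B_x)$. Only $O(N)$ classes matter. By Proposition~\ref{prop:extract}, we obtain $c\ge0$ and environments converging to a catalyst $s$ such that
\begin{equation}\label{eq:budget}
\cK(s)+c\le d\lambda+\e,\qquad\mathbf P(\mathcal B_x)\ge e^{-(c+o(1))N}.
\end{equation}
Lemma~\ref{lem:grid} and the choice of $\kappa$ show that the first alternative in $\mathcal B_x$ is negligible. We will build a chain contradicting Lemma~\ref{lem: extend}.

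\medskip\noindent\textbf{Step 1: hitting costs.}
Let $I$ be the rate function of
\[\bar\rho=\frac12\rho_t+\frac1{2t}\int_0^t\rho_{t'}\,dt'.\]
This law is sub-Gibbs in every finite set and dominates $\rho_0$, so it is tame in every region. Hence $I$ is finite only at indicators of sets of locally finite perimeter, which we identify with the sets themselves.

Fix a countable basis of open sets $\cO\subseteq\cX$, each depending on a bounded region. Along a subsequence, we can define the lower semicontinuous function
\[\Ih(u)=\sup_{\cO\ni u}\lim_k\big(-N^{-1}\log\mathbf P(\cO\text{ is visited by time }t)\big).\]
A process that visits $\cO$ either is still there at time $t$ or leaves it, which happens at rate $O(h^{-d})$. The probability of a visit thus lies between $\bar\rho(\cO)$ and $O(h^{-d})t\bar\rho(\cO)$, so
\begin{equation}\label{eq:hit}
\Ih\le I\le\Ih+\lambda.
\end{equation}
By \eqref{eq:budget} and compactness, some $F\in\mathcal B$ has $\Ih(F)\le c$.

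\medskip\noindent\textbf{Step 2: histories.}
Suppose that $\Ih(F')\le c'\le c$. We claim that there are sets $\varnothing=E_0\subseteq E_1\subseteq\dots\subseteq E_m=F'$ with
\begin{equation}\label{eq:history}
|(E_j\setminus E_{j-1})\cap Q(2L)|\le\gamma,\qquad I(E_j)\le c'+\lambda\qquad(1\le j\le m).
\end{equation}
Let $\cO$ be a neighbourhood of $F'$. On the event that $\cO$ is visited, record the profile at time zero, then each time its integral over $Q(2L)$ has grown by a further $\gamma/2$, and finally at the first visit. Allowing repetitions, this gives an element of $\cX^m$ for a fixed $m$.

By compactness, some point of $\cX^m$ has $\limsup N^{-1}\log\mathbf P\ge-c'$ for all of its neighbourhoods. Its coordinates are non-decreasing, grow by at most $\gamma$ on $Q(2L)$, and have $\Ih\le c'$. The first has $I_0\le c'$, hence volume at most $\gamma$ by Lemma~\ref{lem:grid}. The last lies in $\overline\cO$. Shrinking $\cO$ and using \eqref{eq:hit} proves the claim.

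\medskip\noindent\textbf{Step 3: localisation.}
Since $|F\cap Q(2L)|\le2^{d+1}v$, there is $r\in(L,2L)$ such that the points of density one of $F$ on $\partial Q(r)$ have area at most $Cv/L$. Let $O=(F\cap Q(3L))\setminus Q(r)$. For $E\subseteq F$, set
\[D(E)=(E\cap Q(r))\cup O,\qquad\tilde I(E)=\min_{E\subseteq E'\subseteq F}I(E').\]
We claim that sets $E\subseteq E'\subseteq F$ of locally finite perimeter satisfy
\begin{equation}\label{eq:WI}
W(D(E),D(E'))\le I(E')-\tilde I(E)\qquad\text{if }I(E')<\infty.
\end{equation}
Indeed, a droplet between $D(E)$ and $D(E')$ has the form $D(E'')$, where $E\subseteq E''\subseteq E'$ and $E''=E'$ outside $Q(r)$. Submodularity and Proposition~\ref{prop:local}(2) give
\begin{align*}
\cE_s(D(E'))-\cE_s(D(E''))&\le\cE_s(E'\cap Q(3L))-\cE_s(E''\cap Q(3L))\\
&\le I(E')-I(E'').
\end{align*}

\medskip\noindent\textbf{Step 4: rearrangement.}
Set $F_0=F$ and $c_0=c$. Given $F_l\subseteq F$ with $\Ih(F_l)\le c_l$, take a history \eqref{eq:history} for $(F_l,c_l)$.
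\begin{itemize}
\item If some term has $\tilde I<c_l-\e$, let $A_l$ be the last such term. Set $c_{l+1}=\tilde I(A_l)$, and let $F_{l+1}\supseteq A_l$ attain this minimum.
\item Otherwise, set $A_l=\varnothing$ and $c_{l+1}=0$, and stop.
\end{itemize}
The procedure stops because $c_l\ge0$ decreases by at least $\e$ each time it continues. Call the terms after $A_l$ the \emph{$l$-th segment}. They satisfy $\tilde I\ge c_l-\e$ and $I\le c_l+\lambda$. Moreover, $\tilde I(A_l)\ge c_{l+1}$, and $I(F_l)=c_l$ for $l\ge1$.

List the segments in decreasing order of $l$. Starting from $D_0=O$, add the droplets $D(E)$ for the successive terms $E$ of this list, obtaining $D_0\subseteq D_1\subseteq\cdots$. The current union contains $D(A_l)$ before the $l$-th segment and $D(F_l)$ after it. So each step adds a volume at most $\gamma$, and the last droplet is $D(F)$. Give $D_0$ the label $\ell_0=0$, and give $D_i$ the label $\ell_i=c_l$ if it comes from the $l$-th segment. We claim that
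\begin{equation}\label{eq:labels}
W(D_i,D_j)\le\ell_j-\ell_i+\lambda+\e\qquad(i<j).
\end{equation}
Within one segment, this follows from \eqref{eq:work} and \eqref{eq:WI}. Otherwise, split the work at the ends of segments and use the same two inequalities. Completing the segment of $D_i$ costs at most $\e$, and nothing if $i=0$. Each full segment $l$ in between costs at most $c_l-c_{l+1}$. Reaching $D_j$ within its own segment $l$ costs at most $c_l+\lambda-c_{l+1}$. These bounds add up to \eqref{eq:labels}.

Finally, for droplets $X\subseteq F\cap Q(r)$, the common boundary of $X$ and $O$ consists of points of density one of $F$ on $\partial Q(r)$. Hence
\[|\cE_s(X\cup O)-\cE_s(X)-\cE_s(O)|\le Cv/L\le\e/2.\]
Removing $O$ from every $D_i$ thus changes each work by at most $\e$. We obtain a $\gamma$-chain of final volume at least $v$, and $\cW_{\lambda+2\e}\le c$ by \eqref{eq:labels}. By \eqref{eq:budget} and Lemma~\ref{lem:extend}, $\lambda(2\gamma)\le\lambda+3\e$, contrary to our choice of $\e$ and $\gamma$.
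\end{proof}

\subsection{Proof of Theorems~\ref{th:lower} and~\ref{th:main}}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
By Proposition~\ref{prop:bound}, with averaged probability $1-o(1)$, none of the events $\mathcal B_x$ with $|x|_\infty\le2n$ occurs. We claim that all the integrals $\int_{hx+Q(L)}u_h$ with $|x|_\infty\le2n$ then stay below $v$ until time $t$.

They do so initially. Consider the first flip after which one of them, at $x$ say, is at least $v$. Then $x$ is within distance $2L/h$ of $\Lambda$, and all the integrals are at most $v+o(1)$. Since $Q(2L)$ is a union of $2^d$ translates of $Q(L)$, the profile seen from $x$ lies in $\mathcal B$, a contradiction. Consequently,
\[\E\rho_t\Big[\int_{Q(L)}u_h\Big]\le v+o(1).\]

The infinite-volume dynamics from minus is dominated by the one started from $\rho_0$. As $n/t\to\infty$, finite speed of propagation shows that the law of the latter at time $t$ is within $o(1)$ of $\rho_t$ on $Q(2L)_h$. Translation invariance gives $\limsup m(t)\le-m^*+Cv/L^d$. It remains to let $L\to\infty$.
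\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We have $\lambda_c\in(0,\infty)$ by Proposition~\ref{prop:finite}. Fix $J$, and compare the dynamics with those in a fixed box with plus and minus boundary conditions. This shows that every limit point of the law of $\sigma_t$, as $h\to0$, lies between $\mu^-$ and $\mu^+$.

If $\lambda>\lambda_c$, Theorem~\ref{th:upper} then implies that $\mathbf E\sigma_t(x)\to\mu^+(\sigma_x)$ in $L^1(\P)$ for each $x$. Any sequence of fields has a subsequence along which this convergence holds almost surely for all $x$. A law dominated by $\mu^+$ and having the same one-site marginals equals $\mu^+$, which proves the result. The case $\lambda<\lambda_c$ follows in the same way from Theorem~\ref{th:lower}.
\end{proof}

\section{Future directions}\label{sec:future}

The restrictions on $\beta$ enter only through Theorem~\ref{th:wouts} and the continuity of $\tau$ in $\beta$. Removing them is therefore a question about the equilibrium model.

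We have not solved the variational problem. In particular, we do not know whether an optimal catalyst exists, or whether a nearly optimal one uses a single barrier or several in succession.

Finally, the initial condition may matter. Under $\mu^-$, a region cut off by deleted edges is already positively magnetised with probability about one half, whereas from the minus configuration it must first nucleate. It would be interesting to know whether the dynamics started from $\mu^-$ has a strictly smaller threshold.

\end{document}
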